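# Metastability of spiking networks: the whole active phase, general firing rates, and a Harris inequality without positive correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spiking network of Ferrari, Galves, Grigorescu and Löcherbach. For the hard-threshold firing rate on $\mathbb Z^d$, we prove that the extinction time in a large box is asymptotically exponential for every leak rate below the critical one, and asymptotically deterministic above it. For small leak rates we prove the exponential law for general firing rates, including sigmoid and linear ones, on all connected graphs of bounded degree and on Erdős–Rényi graphs. The lattice results come from a new inequality $\mathbb P(A\cap B)\ge(\mathbb P(A)\mathbb P(B))^K$ for monotone Markov chains that need not have positive correlations. It extends the Bezuidenhout–Grimmett theorem beyond spin systems. In particular, the critical contact process with stirring dies out in every dimension.

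## 1. Introduction

### 1.1 The model and previous results

A network is a directed graph without loops. An undirected edge stands for a connection in both directions. Each neuron $v$ has a potential $X_v\in\{0,1,2,\dots\}$ and is *active* if $X_v>0$. It *spikes* at rate $\phi(X_v)$, where $\phi(0)=0$. A spike resets $X_v$ to $0$ and adds $1$ to the potential of each out-neighbour. Each neuron also *leaks* at rate $\gamma>0$, which resets its potential to $0$.

On a finite network started with all neurons active, let $\tau$ be the first time at which none is active. Following [CGOV], metastability means that $\tau/\mathbb E\tau\Rightarrow\mathrm{Exp}(1)$ as the network grows.

For the hard threshold $\phi(x)=\mathbf 1_{x>0}$ on $\mathbb Z$, there is a critical leak rate $\gamma_c\in(0,\infty)$ [FGGL]. André [A] proved metastability on intervals for $\gamma<\gamma_c'$, where $\gamma_c'\le\gamma_c$ is a half-line critical value. André and Planche [AP] proved that $\tau/\mathbb E\tau\to1$ on intervals for $\gamma>1$, and proved metastability on complete graphs. For other firing rates, the metastability theorems I know of concern complete graphs [La, LM].

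Two questions remained.

1. Does the change of behaviour occur exactly at the critical point, in every dimension? Romaro, Najman and André [RNA] conjecture this for $d=1$ and give simulations for $d=2,3$.
2. Does metastability hold for realistic firing rates and networks? André [A] expects it for a sigmoid $\phi$ on a random graph. Such systems lack the monotonicity and duality on which his proof rests.

For the contact process, metastability in the whole active phase of $\mathbb Z^d$ [M] rests on the block construction of Bezuidenhout and Grimmett [BG]. Bezuidenhout and Gray [BGr] extended that construction to attractive spin systems. It uses positive correlations. By a theorem of Harris [H], a monotone chain preserves positive correlations only if all its jumps are between comparable states.

A spike violates this condition, and so does an exchange of the states of two sites (*stirring*). Marchand, Marcovici and Siest [MMS] identify this obstacle and leave open whether the critical contact process with stirring dies out. The recent sharpness theorem of Campailla and Swart [CS] for additive systems concerns the extinct phase.

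### 1.2 Results for spiking networks

Let $B_N=[-N,N]^d\cap\mathbb Z^d$. Distances in $\mathbb Z^d$ are in the supremum norm.

**Theorem A.** Let $d\ge1$ and $\phi(x)=\mathbf 1_{x>0}$, and let $\tau_N$ be the extinction time on the nearest-neighbour graph $B_N$. There is $\gamma_c(d)\in(0,\infty)$, with $\gamma_c(1)=\gamma_c=\gamma_c'$, such that:

1. If $\gamma<\gamma_c(d)$, then $\tau_N/\mathbb E\tau_N\Rightarrow\mathrm{Exp}(1)$ and $\log\mathbb E\tau_N\asymp N^d$.
2. If $\gamma=\gamma_c(d)$, activity started from a finite subset of $\mathbb Z^d$ dies out almost surely, and the only invariant law is the point mass at the silent state.
3. If $\gamma>\gamma_c(d)$, then $\tau_N/\log N$ converges in $L^1$ to a positive constant.

For a general network on $n$ neurons, let $d_v$ be the in-degree of $v$, and put $\phi^*(k)=\max_{j\le k}\phi(j)$. The *reciprocal graph* joins two neurons if they are connected in both directions.

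**Theorem B.** For all $\Delta,\delta,M>0$ there is $\gamma_0>0$ with the following property. Fix $\gamma\in(0,\gamma_0)$. Consider any sequence of networks and firing rates with $n\to\infty$ such that

- $\phi(k)\ge1$ for $k\ge1$, and $\sum_v\phi^*(3d_v)\le Mn$;
- the reciprocal graph is connected and contains a tree with at least $\delta n$ vertices and maximal degree at most $\Delta$.

Then, for arbitrary positive initial potentials, $\tau/\mathbb E\tau\Rightarrow\mathrm{Exp}(1)$ and $\log\mathbb E\tau\asymp n$.

By a change of time scale, it suffices that $\inf_{k\ge1}\phi(k)>0$. For such $\phi$, monotone or not, the theorem covers:

- all connected undirected graphs of bounded degree;
- the giant component of $G(n,p)$ with $np\ge c>1$, if $\phi$ is bounded (for example, sigmoid);
- the giant component of $G(n,c/n)$ with $c>1$, if $\phi$ grows at most linearly.

The last two cases use the fact that, for $c>1$, $G(n,c/n)$ contains a path of length $\delta(c)n$ with probability tending to one [AKS]. A counterpart for the contact process on graphs of bounded degree, which uses monotonicity, is in [MMVY].

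I do not determine the optimal $\gamma_0$ in Theorem B, nor the limit law of $\tau_N$ at criticality in Theorem A.

### 1.3 A general theorem on particle systems

Configurations are now subsets of $\mathbb Z^d$. Each site is emptied at rate $\gamma>0$ (a *death*). In addition, each map $m$ in a given family is applied at rate $r_m>0$. Each $m$ reads and changes only the sites of its *support*, a set of diameter at most $R$. We assume:

- **(H1)** Each $m$ is increasing, and $m(\emptyset)=\emptyset$. The family, with its supports and rates, is invariant under translations, permutations of coordinates and sign changes of coordinates.
- **(H2)** A map vacates at most one site: $|\eta\setminus m(\eta)|\le1$ for all $\eta$.
- **(H3)** Some $m$ has $e_1\in m(\{0\})$. For every finite set $Q$, some composition of maps sends $\{0\}$ to a superset of $Q$.

The system is *additive* if $m(A\cup B)=m(A)\cup m(B)$ for all $m,A,B$. Write $\xi^A_t$ for the process started from $A$. The system *survives* if $\xi^{\{0\}}$ stays nonempty forever with positive probability.

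The process *restricted to* a set $D$ uses the maps $\eta\mapsto m(\eta)\cap D$. Let $\tau_N$ be the extinction time of the process restricted to $B_N$ and started from $B_N$. Let $\nu$ be the upper invariant law, that is, the limit law of $\xi_t^{\mathbb Z^d}$.

**Theorem C.** Assume (H1)–(H3).

**(a)** Survival is an open condition on the rates. In particular, there is $\gamma_c\in[0,\infty)$ such that the system survives if and only if $\gamma<\gamma_c$. In that case it also survives when restricted to $[0,\infty)\times[-b,b]^{d-1}$, for some $b$.

Suppose also that the system is additive.

**(b)** If $\gamma<\gamma_c$, then $\tau_N/\mathbb E\tau_N\Rightarrow\mathrm{Exp}(1)$ and $\log\mathbb E\tau_N\asymp N^d$. Moreover $\nu\ne\delta_\emptyset$, and for every $A$,
$$\xi^A_t\Rightarrow\mathbb P(\xi^A\text{ survives})\,\nu+\mathbb P(\xi^A\text{ dies out})\,\delta_\emptyset .$$

**(c)** If $\gamma>\gamma_c$, then $\tau_N/\log N$ converges in $L^1$ to a positive constant.

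The contact process with stirring is additive and satisfies (H1)–(H3). Hence **it dies out at criticality, for every dimension and stirring rate**, which answers the question in [MMS]. Parts (a) and (b) are the main content of Theorem C. Part (c) combines known arguments.

The proofs use only standard tools, including the Harris–FKG inequality for independent variables and for Poisson processes.

## 2. A Harris inequality with an exponent

**Theorem D.** Consider a continuous-time Markov chain on a finite partially ordered set, with rates $q(a,b)$. Suppose that its semigroup $P_t$ preserves decreasing functions. Suppose that, for each state $a$, every $b$ incomparable with $a$ and with $q(a,b)>0$ can be assigned a common lower bound $b^-$ of $a$ and $b$, so that
$$\sum_{b:\,b^-=c}q(a,b)\le\Lambda\,q(a,c)\qquad\text{for all }c<a.$$
Put $K=2+3\Lambda$. Then, for all decreasing $f,g\ge0$ and all $t\ge0$,
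$$P_t\big((fg)^K\big)\ge(P_tf\cdot P_tg)^K.\tag{1}$$
In particular, from a deterministic initial state, any two decreasing events $A,B$ of the state at time $t$ satisfy $\mathbb P(A\cap B)\ge(\mathbb P(A)\mathbb P(B))^K$.

The exponent depends neither on $t$ nor on the number of states. The proof adapts the usual semigroup proof of Harris's theorem.

*Proof.* By approximation we may assume $f,g>0$. Put $f_s=P_{t-s}f$ and $g_s=P_{t-s}g$. These are positive and decreasing. It suffices to show that $P_s((f_sg_s)^K)$ is nondecreasing in $s\in[0,t]$. Its derivative is $P_s$ applied to the function
$$a\mapsto(f_sg_s)^K(a)\sum_{b\ne a}q(a,b)\,\Psi(x_b,y_b),$$
where $x_b=f_s(b)/f_s(a)$, $y_b=g_s(b)/g_s(a)$, and
$$\begin{aligned}\Psi(x,y)&=(xy)^K-1-K(x-1)-K(y-1)\\&=\big[(xy)^K-1-K(xy-1)\big]+K(x-1)(y-1).\end{aligned}$$
The bracket is nonnegative by convexity. If $b$ is comparable with $a$, then $(x_b-1)(y_b-1)\ge0$, so $\Psi(x_b,y_b)\ge0$.

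Let $x\ge1$ and $p=K/(K-1)\le2$. The convex function $y\mapsto\Psi(x,y)$ is minimal at $y=x^{-p}$. Since $x^{-p}\le1-p(x-1)+\frac12p(p+1)(x-1)^2$,
$$\Psi(x,y)\ge(K-1)(1-x^{-p})-K(x-1)\ge-\tfrac32K(x-1)^2 .$$
The same holds with $x$ and $y$ exchanged, and $\Psi\ge0$ if $x,y\le1$.

Fix $c<a$ and put $z=x_cy_c$. If $b^-=c$, then $x_c\ge\max(1,x_b)$ and $y_c\ge\max(1,y_b)$. Therefore $\Psi(x_b,y_b)\ge-\frac32K(z-1)^2$. On the other hand,
$$\Psi(x_c,y_c)\ge z^K-1-K(z-1)\ge\tfrac12K(K-1)(z-1)^2.$$
So $c$ and the states assigned to it together contribute at least $\frac12K\,q(a,c)(z-1)^2(K-1-3\Lambda)\ge0$ to the sum. ∎

If two monotone kernels satisfy (1) with the same $K$, so does their product, by applying (1) twice. Hence (1) also holds when the rates are piecewise constant in time.

## 3. A contour estimate

We use the standard contour argument for oriented percolation (compare [D]) in the following form.

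Let $w\ge1$ and $T\ge2w$ be integers. The vertices are the integer points $(i,j)\in[0,w]\times[0,T]$ with $i+j$ even. The edges are $(i,j)\to(i\pm1,j+1)$. Vertices are randomly open or closed, and an edge is open if its lower endpoint is open. Assume that, for some $\rho\le1/2$ and every set $\Sigma$ of vertices,
$$\mathbb P(\text{all of }\Sigma\text{ is closed})\le(\rho/4)^{8|\Sigma|}.\tag{2}$$

**Lemma 1.** (i) For any vertices $(a,0)$ and $(b,T)$, the probability that no open path leads from the first to the second is at most $16\rho+6T\rho^w$.

(ii) The probability that no open path leads from row $0$ to row $T$ is at most $18T\rho^w$.

*Proof.* (i) Each unit square has an edge as one diagonal. Call the other diagonal its dual edge. Suppose $(b,T)$ is not reached. Delete the vertices reached from $(a,0)$, and let $U$ be the component of $(b,T)$ in the remaining undirected graph.

Both $U$ and its complement are connected. So the edges between them are dual to a self-avoiding path that joins the two boundary arcs between $(a,0)$ and $(b,T)$. Traverse this path from the left arc to the right arc. Each rightward step crosses an edge directed into $U$, and that edge is closed.

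Let $\ell$ be the length of the dual path. Its horizontal displacement is nonnegative unless one end is on the bottom side and the other on the top. In that case $\ell\ge2w$, and the displacement is at least $-w\ge-\ell/2$. So at least $\ell/4$ steps go right, and the path determines at least $\ell/8$ closed vertices. A given path therefore occurs with probability at most $(\rho/4)^\ell$.

If $\ell<w$, the path does not join opposite sides. It then has an end on the bottom within distance $\ell$ of $(a,0)$, or on the top within distance $\ell$ of $(b,T)$. There are at most $4\ell\cdot4^\ell$ such paths. For any $\ell$ there are at most $3T\cdot4^\ell$ paths. Summing over $\ell$ gives (i).

(ii) Add $2w$ open rows below and above the rectangle, and repeat the argument. The height is now at most $3T$. Paths with $\ell<w$ cross no closed edge, so they do not occur. ∎

## 4. The block construction

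Assume (H1)–(H3). We follow the scheme of [BG], as presented in [Li, Part I], with Theorem D replacing positive correlations.

### 4.1 Conventions

All processes are built from the same independent Poisson processes of *map marks* and *death marks*. They are increasing in the initial state and in the restricting set. A mark *touches* the sites of its support. Let $\lambda<\infty$ be the total rate of the maps touching a given site.

Put $c_0=e^{-\lambda}(1-e^{-\gamma})$. Given at most $k$ sites and a unit time interval, with probability at least $c_0^k$ no map touches these sites and each receives a death mark. We then say that they are *killed*. Hence every process $\eta$, restricted or not, satisfies
$$\mathbb P(0<|\eta_t|\le k)\le c_0^{-k}\big[\mathbb P(\eta_t\ne\emptyset)-\mathbb P(\eta_{t+1}\ne\emptyset)\big].\tag{3}$$

A *script* is a finite sequence of maps together with a box containing their supports. It *runs* during a time interval if the marks touching the box in that interval are exactly these maps, in order. This has positive probability. By (H1) and (H3), scripts can carry occupation along any nearest-neighbour path in the restricting set. A script can also fill any given finite set from a single particle, provided its box lies in the restricting set.

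### 4.2 Exits from a box

Let $Q$ be a cube centred at $0$. Its translates are called *seeds*. For large $L$, let $\zeta$ be the process started from $Q$ and restricted to $B_L$.

A pair $(y,t)$ with $y\notin B_L$ is an *exit* if a map $m$ is applied at time $t$ and $y\in m(\zeta_{t-})$. Its *label* is $(y,\lceil t\rceil)$. Let $E_t$ be the set of labels of the exits up to time $t$.

**Lemma 2.** Order pairs of sets by inclusion, and put $K=2+3\lambda/\gamma$. Any two decreasing events $A,B$ of $(\zeta_t,E_t)$ satisfy $\mathbb P(A\cap B)\ge(\mathbb P(A)\mathbb P(B))^K$.

*Proof.* Between integer times, the pair is a finite homogeneous chain driven by increasing maps. By (H2), a jump from $(\eta,E)$ to an incomparable state vacates exactly one site $x$. The state $(\eta\setminus\{x\},E)$ is then a common lower bound. It is reached at rate at least $\gamma$, and the incomparable jumps vacating $x$ have total rate at most $\lambda$. Apply Theorem D. ∎

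**Lemma 3.** For fixed $Q$ and $k$,
$$\limsup_{L,U\to\infty}\mathbb P(|\zeta_U|\le k,\ |E_U|\le k)\le\mathbb P(\xi^Q\text{ dies out}).$$

*Proof.* Let $F$ be the event on the left and $F'$ the event on the right. Let $\mathcal G_{L,U}$ be generated by all map marks and by the death marks in $B_L\times[0,U]$. Then $F\in\mathcal G_{L,U}$. These $\sigma$-fields increase to the full $\sigma$-field, so $Y=\mathbb P(F'\mid\mathcal G_{L,U})$ tends to $\mathbf 1_{F'}$ in $L^2$ as $L,U\to\infty$.

List in order of time the first exit with each label in $E_U$, followed by the points $(y,U)$ with $y\in\zeta_U$. Break ties lexicographically. On $F$ the list has at most $2k$ entries.

For an entry $(y,t)$, the map marks touching $y$ cut $(t,t+2)$ into intervals. Call the entry *sealed* if each of these intervals contains a death mark at $y$. If all entries are sealed, then every particle that exits by time $U$, and every particle of $\zeta_U$, dies before another map touches it. In that case $F'$ occurs.

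Given $\mathcal G_{L,U}$, the sealing events are increasing in the remaining death marks. By the Harris–FKG inequality, $Y\ge\prod_jp_j$, where $p_j$ is the conditional probability that entry $j$ is sealed. The variable $p_j$ is a positive function of the map marks touching the entry's site after a stopping time. By the strong Markov property, its law, given that entry $j$ exists, does not depend on $j,L,U$.

So for each $\varepsilon>0$ there is $c>0$, independent of $L$ and $U$, with $\mathbb P(F,\,Y<c)\le\varepsilon$. Since $\limsup\mathbb P(Y\ge c)\le\mathbb P(F')$, the lemma follows. ∎

### 4.3 Moving a seed

For $\sigma\in\{\pm1\}^d$ and $1\le i\le d$, put
$$O_\sigma=\{y:\sigma_jy_j\ge0\text{ for all }j\},\qquad O_{\sigma,i}=\{y\in O_\sigma:\sigma_iy_i>L\}.$$

**Proposition 4.** Suppose the system survives, and let $\varepsilon\in(0,1)$. There are $Q$, $L>R$ and $H$ such that the process $\zeta'$ started from $Q$ and restricted to $B_{2L}$ satisfies the following for all $\sigma$ and $i$.

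- *Top move.* For each $t\in[H/4,H/2]$, with probability at least $1-\varepsilon$, $\zeta'_t$ contains a seed centred in $O_\sigma$.
- *Side move.* With probability at least $1-\varepsilon$, there is $t\le H/2$ such that $\zeta'_t$ contains a seed centred in $O_{\sigma,i}$.

Moreover, some script with box inside $B_L$ fills $Q$ from $\{0\}$.

*Proof.* **Constants.** Put $\kappa=(2K)^{d2^d}$. Iterating Lemma 2 shows that at most $d2^d$ decreasing events, each of probability $p$, have an intersection of probability at least $p^\kappa$. Put $\delta=(\varepsilon/2)^\kappa$.

By ergodicity of the marks under translations, almost surely $\xi^{\{x\}}$ survives for some $x$. So we can choose $Q$ with
$$\mathbb P(\xi^Q\text{ dies out})<\delta^{2K}<\delta/2 .$$
Choose a script, with box $B_r\supset Q$, that fills $Q$ from $\{0\}$. Let $\alpha\in(0,1)$ be the probability that it runs in a unit time interval. Choose $J$ with $(1-\alpha)^J\le\varepsilon/2$, and put
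$$r'=2r+R,\qquad k'=2(2r'+1)^dJ,\qquad k=d2^dk'.$$
By (3), there is $t_0$ such that $\mathbb P(|\xi^Q_t|\le k)<\delta/2$ for all $t\ge t_0$.

**Choice of the box.** Let
$$U=U(L)=\inf\{t\ge t_0:\mathbb P(|\zeta_t|\le k)\ge\delta\}.$$
This is finite because $\zeta$ dies out. On any bounded time interval, $\zeta=\xi^Q$ with probability tending to one as $L\to\infty$. Hence $U(L)\to\infty$, and by continuity $\mathbb P(|\zeta_U|\le k)=\delta$ for large $L$.

By Lemma 3, we can fix such an $L\ge R+r$ with $U\ge2t_0+1$ and
$$\mathbb P(|\zeta_U|\le k,\ |E_U|\le k)\le\delta^{2K}.$$
Lemma 2 then gives $\mathbb P(|E_U|\le k)\le\delta$. Also $\mathbb P(|\zeta_t|\le k)\le\delta$ for all $t\in[t_0,U]$.

The sets $O_\sigma$ cover $\mathbb Z^d$, and the sets $O_{\sigma,i}$ cover the complement of $B_L$. The lattice symmetries act transitively on each family. By the choice of $\kappa$,
$$\mathbb P(|\zeta_t\cap O_\sigma|\le k')\le\varepsilon/2\qquad(t_0\le t\le U),\tag{4}$$
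$$\mathbb P(\text{at most }k'\text{ labels in }E_U\text{ have their site in }O_{\sigma,i})\le\varepsilon/2.\tag{5}$$
Put $H=2(U+1)$.

**Top move.** Here $t-1\in[t_0,U]$. By (4), with probability at least $1-\varepsilon/2$, the set $\zeta_{t-1}\cap O_\sigma$ contains $J$ sites at mutual distances greater than $r'$. The translates of the script to these sites run independently during $(t-1,t]$. All of them fail with probability at most $\varepsilon/2$.

**Side move.** Go through the exits into $O_{\sigma,i}$ up to time $U$ in order of time. Select $(y,t)$ unless an already selected $(y',t')$ has $|y-y'|\le r'$ and $t<t'+1$. Stop after $J$ selections. A selected exit and those it excludes carry at most $2(2r'+1)^d$ labels. By (5), we make $J$ selections with probability at least $1-\varepsilon/2$.

The *trial* at a selected exit $(y,t)$ succeeds if the script translated to $y$ runs during $(t,t+1]$. Since $y\in\zeta'_t$ and $y+B_r\subset B_{2L}$, a success gives the required seed.

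Let $Z_j(s)$ equal $1$ until trial $j$ starts. Afterwards, let it be $(1-\alpha)^{-1}$ times the conditional probability, given the marks up to time $s$, that trial $j$ fails. The $Z_j$ are bounded martingales of finite variation. Different trials involve disjoint sets of marks, so the $Z_j$ have no common jumps and their product is a martingale.

If $J$ trials start and all fail, this product ends at $(1-\alpha)^{-J}$. That event therefore has probability at most $(1-\alpha)^J\le\varepsilon/2$. ∎

**Proposition 5.** Suppose the system survives, and let $\rho\in(0,1/2]$. There are $Q,L,H$ as in Proposition 4 with the following property, which persists under small changes of the rates.

Let $z_0,\dots,z_w$ be a self-avoiding nearest-neighbour path. Consider a process restricted to a set containing all the boxes $Lz_i+B_{5L}$. Call $(i,j)$ *occupied* if at time $jH$ the process contains a seed centred in $Lz_i+B_{2L}$. Then the vertices of Section 3 can be declared open or closed so that (2) holds, and every open edge from an occupied vertex leads to an occupied vertex.

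*Proof.* Apply Proposition 4 with a small $\varepsilon$. Let $x\in B_{2L}$ and $e=\pm e_i$. Starting from $x+Q$, make a side move in coordinate $i$. It ends at a stopping time $s\le H/2$. Then make two top moves, each of duration $(H-s)/2$. In each move, choose $\sigma$ to point from the current centre towards $Le$.

Initially the distance to $Le$ is at most $3L$ in coordinate $i$, and at most $2L$ in the others. Each move changes each coordinate by at most $2L$, and the side move changes coordinate $i$ by at least $L$. So after each move the centre lies in $Le+B_{2L}$, and all three moves take place inside $B_{5L}$.

Thus the process started from $x+Q$ and restricted to $B_{5L}$ contains a seed centred in $Le+B_{2L}$ at time $H$, except with probability at most $3\varepsilon$. These are finitely many probabilities for a finite chain. So the bound $4\varepsilon$ holds for all nearby rates.

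For each occupied $(i,j)$, choose the lexicographically first seed witnessing this. Declare $(i,j)$ closed if the process started from that seed at time $jH$, restricted to $Lz_i+B_{5L}$, fails to occupy one of the successors of $(i,j)$. Declare all other vertices open.

Given the past at time $jH$, each vertex of row $j$ is closed with probability at most $8\varepsilon$. Vertices of that row whose $z_i$ are at mutual distances at least $12$ are conditionally independent. Conditioning row by row gives
$$\mathbb P(\text{all of }\Sigma\text{ is closed})\le(8\varepsilon)^{|\Sigma|/23^d}.$$
This implies (2) when $\varepsilon$ is small. ∎

**Proof of Theorem C(a).** Suppose the system survives. Take $\rho=1/64$, $z_i=(i+5)e_1$ and $b=5L$. With positive probability, the process started from $\{0\}$ and restricted to $[0,\infty)\times[-b,b]^{d-1}$ builds a seed at $Lz_0$. By Lemma 1(i) with $T=2w\to\infty$, it then survives with probability at least $3/4$. The same holds for nearby rates.

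Survival is monotone in $\gamma$. It fails for $\gamma>\lambda(R+1)^d$, because $\mathbb E|\xi_t^{\{0\}}|$ then decays exponentially. So the set of $\gamma$ with survival is $(0,\gamma_c)$ for some finite $\gamma_c\ge0$. ∎

## 5. Extinction times on the lattice

In this section the system is also additive. For the process $\eta$ restricted to $D$ and a finite set $W\subset D$, put
$$W_t=\{x\in D:\eta^{\{x\}}_t\cap W\ne\emptyset\}.$$
By additivity, $\eta^A_t$ meets $W$ exactly when $A$ meets $W_t$.

Inequality (3) also holds with $W_t$ in place of $\eta_t$. To see this, build a copy $W'$ of $W_t$ from the marks in $(1,t+1]$. Then $W_{t+1}$ is empty if $W'$ is empty, or if the sites of $W'$ are killed during $(0,1]$.

### 5.1 The active phase

Let $\gamma<\gamma_c$, and let $\eta$ be restricted to $B_N$. We apply Proposition 5 to a path $z_0,\dots,z_w$ that visits each site of $B_{\lfloor N/L\rfloor-5}$ exactly once. Then $w\asymp N^d$. Every site of $B_N$ is within distance $7L$ of some $Lz_i$ with $i$ even, and of some $Lz_i$ with $i$ odd.

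Take $\rho=1/64$ and $T=\lfloor\rho^{-w/2}\rfloor$. Lemma 1(i) gives $\mathbb P(\tau_N>TH)\ge1/2$ for large $N$. Killing all of $B_N$ gives $\mathbb E\tau_N\le c_0^{-|B_N|}$. Hence $\log\mathbb E\tau_N\asymp N^d$.

**Lemma 6.** For each $\varepsilon>0$ there is $k$ such that, for all large $N$, all $u\in[N^{d+1},N^{d+2}]$, and all $A,W\subset B_N$ with more than $k$ elements each,
$$\mathbb P(\eta^A_u\cap W\ne\emptyset)\ge1-4\varepsilon .$$

*Proof.* Use Proposition 5 with $16\rho<\varepsilon$. Write $u=1+TH+u'$ with $T$ an integer and $u'\in[1,1+H)$. For large $N$ we have $T\ge2w$ and $16\rho+6T\rho^w\le\varepsilon$.

From each $x\in A$, a script of bounded size carries occupation to a nearby $Lz_a$ with $a$ even and builds a seed there. Scripts at well-separated sites run independently. So if $k$ is large, such a seed is present at time $1$ with probability at least $1-\varepsilon$. Condition on the past at that time, fix such an $a$, and start the percolation comparison.

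For $y\in W$, choose $b\equiv T\pmod 2$ with $|Lz_b-y|\le7L$. By Lemma 1(i), with probability at least $1-\varepsilon$ there is a particle within distance $9L$ of $y$ at time $1+TH$. By Markov's inequality, with probability at least $1-2\varepsilon$ this holds for at least half of the sites $y\in W$.

Each such $y$ is occupied at time $u$ if a script of bounded size runs during the remaining time $u'$. The probability of this is bounded below, and well-separated scripts are again independent. If $k$ is large, one of them runs with probability at least $1-\varepsilon$. ∎

**Proof of Theorem C(b).** Put $F_N(t)=\mathbb P(\tau_N>t)$ and $\beta_N=\mathbb E\tau_N$, so that $\beta_N\to\infty$. Monotonicity gives $F_N(s+t)\le F_N(s)F_N(t)$. Hence $F_N(2j\beta_N)\le2^{-j}$, and the variables $\tau_N/\beta_N$ are uniformly integrable. Let $F$ be the tail function of a subsequential limit law. That law has mean one.

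Take $W=B_N$ and $u=N^{d+1}$. The marks in three consecutive intervals of lengths $s,u,t$ are independent, so Lemma 6 gives
$$F_N(s+t)\ge F_N(s+u+t)\ge(1-4\varepsilon)\,\mathbb P(|\eta^{B_N}_s|>k)\,\mathbb P(|W_t|>k).$$
By (3), $\mathbb P(|\eta^{B_N}_s|>k)\ge F_N(s)-c_0^{-k}[F_N(s)-F_N(s+1)]$. The last factor satisfies the same bound with $t$ in place of $s$.

Now take $s=a\beta_N$ and $t=b\beta_N$, where $a,b>0$ and $a,b,a+b$ are continuity points of $F$. The error terms vanish along the subsequence. Letting $\varepsilon\to0$ gives $F(a+b)=F(a)F(b)$. By right-continuity this holds for all $a,b\ge0$. Since the mean is one, $F(a)=e^{-a}$.

For the infinite system, Lemma 6 gives $\nu\ne\delta_\emptyset$. Fix a finite $W$ and define $W_s$ with $D=\mathbb Z^d$. For $t\ge2s$,
$$\mathbb P(\xi^A_t\cap W\ne\emptyset)\le\mathbb P(\xi^A_s\ne\emptyset)\,\mathbb P(W_s\ne\emptyset).$$
For large $t$, choose $N$ with $t-2s\in[N^{d+1},N^{d+2}]$. Then $N\to\infty$ with $t$, and Lemma 6 gives
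$$\liminf_{t\to\infty}\mathbb P(\xi^A_t\cap W\ne\emptyset)\ge(1-4\varepsilon)\,\mathbb P(|\xi^A_s|>k)\,\mathbb P(|W_s|>k).$$
Let $s\to\infty$, use (3), and then let $\varepsilon\to0$. Both bounds tend to $\mathbb P(\xi^A\text{ survives})\,\nu\{\eta:\eta\cap W\ne\emptyset\}$. These probabilities, over all finite $W$, determine the limit law. ∎

### 5.2 The extinct phase

The first step below is Swart's argument [S], which is developed for general additive systems in [CS]. Under (H2) it is short. The second step follows [DL, AP].

**Proof of Theorem C(c).** Let $\gamma>\gamma_c$, and let $G$ be the generator on finite sets. Suppose that $Z_U=\int_0^U\mathbb E|\xi^{\{0\}}_t|\,dt$ tends to infinity. The functions
$$h_U(A)=Z_U^{-1}\int_0^U\mathbb E|\xi^A_t|\,dt$$
are increasing and subadditive, vanish at $\emptyset$, and equal $1$ on singletons. By the backward equation, $Gh_U(A)\ge-|A|/Z_U$. So a pointwise subsequential limit $h$ satisfies $Gh\ge0$.

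Let $G'$ be the generator with death rate $\gamma'\in(\gamma_c,\gamma)$, and put $S(A)=\sum_{x\in A}[h(A)-h(A\setminus\{x\})]$. Then $G'h\ge(\gamma-\gamma')S$.

Each jump changes $h$ by at most $C=(R+1)^d$. By (H2), the rate-weighted sum of the negative parts of these changes is at most $(\lambda+\gamma)S$. So the rate-weighted sum of their absolute values is at most $G'h+2(\lambda+\gamma)S$.

Put $f=1-e^{-\varepsilon h}$. Since $1-e^{-x}\ge x-x^2$ for $|x|\le1$, for small $\varepsilon$ we get
$$\varepsilon^{-1}e^{\varepsilon h}G'f\ge(1-\varepsilon C)\,G'h-2\varepsilon C(\lambda+\gamma)S\ge0 .$$
Thus $f$ is bounded and subharmonic, with $f(\emptyset)=0<f(\{0\})$. The system therefore survives at $\gamma'$, a contradiction.

Hence $\mathbb E|\xi_t^{\{0\}}|$ is integrable. It is submultiplicative by additivity, so it decays exponentially. The function $p(t)=\mathbb P(\xi^{\{0\}}_t\ne\emptyset)$ is supermultiplicative. So for some $\theta\in(0,\infty)$,
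$$p(t)=e^{-\theta t+o(t)}\qquad\text{and}\qquad p(t)\le e^{-\theta t}.$$
It follows that $\mathbb P(\tau_N>t)\le|B_N|e^{-\theta t}$.

Conversely, take $t=(1-\varepsilon)(d/\theta)\log N$. For the process from one site to travel a distance $(\log N)^2$ by time $t$, there must be a chain of $j=\lfloor(\log N)^2/R\rfloor$ successive overlapping map marks. This has probability at most $(\lambda Ct)^j/j!=o(N^{-d})$.

Pack $N^{d-o(1)}$ boxes of radius $\lceil(\log N)^2\rceil$ into $B_N$, at mutual distances greater than $R$. The processes restricted to these boxes are independent, and each survives to time $t$ with probability at least $N^{-d(1-\varepsilon)-o(1)}$. So $\mathbb P(\tau_N>t)\to1$. Together with the tail bound, this gives $\tau_N/\log N\to d/\theta$ in $L^1$. ∎

### 5.3 Proof of Theorem A

Let $\mathcal N(x)$ be the set of neighbours of $x$. The set of active neurons evolves by deaths and by the following maps, each of rate one:
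$$m_x(\eta)=\begin{cases}(\eta\setminus\{x\})\cup\mathcal N(x),&x\in\eta,\\ \eta,&x\notin\eta.\end{cases}$$
These maps are additive and satisfy (H1) and (H2). For (H3), apply them along a walk from $0$ that visits all of $Q$ and ends outside $Q$. The last spike of each site of $Q$ is followed by a spike of a neighbour, so $Q$ ends up active. The restriction to $B_N$ is the network on the graph $B_N$.

Theorem C now gives a critical value $\gamma_c(d)$, statements 1 and 3, and extinction from finite sets at $\gamma_c(d)$.

The dual system [FGGL, A] has the same deaths and the maps
$$\hat m_x(\eta)=\begin{cases}\eta\cup\{x\},&\eta\cap\mathcal N(x)\ne\emptyset,\\ \eta\setminus\{x\},&\text{otherwise}.\end{cases}$$
Indeed, $m_x(A)$ meets $W$ exactly when $A$ meets $\hat m_x(W)$. So each of the two systems survives exactly when the other has a nontrivial upper invariant law.

The dual is also additive and satisfies (H1)–(H3). Applying Theorem C(b) to both systems shows that they survive for the same values of $\gamma$. This completes statement 2.

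In dimension one, $\gamma_c$ and $\gamma_c'$ are the survival thresholds of the dual on $\mathbb Z$ and on the half-line. By Theorem C(a), both equal $\gamma_c(1)$. Finally, restricting to a line gives $\gamma_c(d)\ge\gamma_c>0$. ∎

*Remark.* This dual is a spin system, so its extinction at criticality is also within the scope of [BGr]. With stirring, neither the process nor its dual is a spin system.

## 6. General firing rates and networks: proof of Theorem B

The idea is to compare two rare events. Extinction requires many leaks, and its exponential cost per neuron tends to infinity as $\gamma\to0$. Spikes alone can erase the network's memory, at a cost per neuron that stays bounded. For small $\gamma$, the network therefore regenerates many times before it dies.

The process does not explode. A spike at potential at least $2n$ lowers the total potential by more than $n$, and any spike raises it by less than $n$. So an explosion would need infinitely many spikes at potentials below $2n$, where the rates are bounded.

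Assume $\gamma\le1$ and $n$ large. Extend the given tree $\mathcal T_0$ to a spanning tree $\mathcal T$ of the reciprocal graph. An edge of $\mathcal T$ is *covered* if at least one of its endpoints is active. A state is *covering* if all edges of $\mathcal T$ are covered. A spike at one endpoint activates the other, so only a leak at an endpoint can uncover an edge.

### Step 1: erasing the memory

**Lemma 7.** There is a law $\pi$, supported on covering states with $X_v\le d_v$ for all $v$, such that for every covering state $x$,
$$\mathbb P_x(X(4)\in\cdot)\ge e^{-(4M+5)n}\,\pi(\cdot).$$

*Proof.* Let $V_1,V_2$ be the bipartition of $\mathcal T$. Condition on the absence of leaks in $[0,4]$, which has probability at least $e^{-4n}$. In round $j$, the interval $(j-1,j]$, require that the following neurons spike exactly once and that no others spike:

1. the initially active neurons;
2. the neurons of $V_1$ that are active at time $1$;
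3. all of $V_2$;
4. all of $V_1$.

For round 1, realize the spikes by independent $\mathrm{Exp}(1)$ thresholds. A neuron spikes when its rate, integrated since its previous spike or since time $0$, reaches its next threshold. For an initially active $v$, require the first threshold to be below $1$ and the second to exceed $\phi^*(d_v)$. For any other $v$, require the first to exceed $\phi^*(d_v)$.

Every initially active neuron then spikes before time $1$. Until an unscheduled spike occurs, a neuron that has already spiked, or was initially inactive, has potential at most $d_v$. So no unscheduled spike occurs by time $1$. Round 1 thus has probability at least $(1-e^{-1})^ne^{-Mn}\ge e^{-(M+1)n}$. It ends in a covering state with $X_v\le d_v$ for all $v$.

Every $v\in V_2$ is active after round 2: either it was active at time $1$, or its neighbours in $\mathcal T$ were, and they spiked. Every neuron of $V_1$ is active after round 3. So, whatever the spike times within rounds 2–4, each scheduled spike has rate at least $1$. Each potential $X_v$ stays at most $3d_v$, so the total spike rate is at most $Mn$. The joint density of these spike times is therefore at least $e^{-3Mn}$.

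The final potential of $v$ is the number of its in-neighbours whose spike in rounds 3–4 came after its own. This does not depend on $x$. Let $\pi$ be the law of the final state when those spike times are independent and uniform in their rounds. ∎

### Step 2: covering and survival

Split the spike rate of an active neuron as $1+(\phi(X_v)-1)$, and drive the first part by a rate-one Poisson clock. Call $v$ *good in slot $j$* if, during $(jh,(j+1)h]$, this clock rings and the leak clock of $v$ does not. These events are independent, and each fails with probability at most $e^{-h}+\gamma h$.

Let $e,e'$ be equal or adjacent edges of $\mathcal T$, all of whose endpoints are good in slot $j$. If $e$ is covered at time $jh$, then $e'$ is covered at time $(j+1)h$. Indeed, a common endpoint is either active at time $jh$, or is activated during the slot by the other endpoint of $e$. No leak then uncovers $e'$ during the slot.

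Given any two edges $e,e'$ of $\mathcal T$, follow a path in $\mathcal T$ from $e$ to $\mathcal T_0$, go around $\mathcal T_0$ using each edge twice, and follow a path to $e'$. After repeating the last term if necessary, we obtain a sequence $e=e_0,\dots,e_w=e'$ with these properties:

- consecutive terms are equal or adjacent;
- $w$ is even and $\delta n\le w\le4n$;
- each neuron belongs to at most $2\Delta+5$ terms.

Declare $(i,j)$ open if all endpoints of $e_{i-1},e_i,e_{i+1}$ (where defined) are good in slot $j$. Along an open path, coverage of $e_i$ at time $jh$ passes from each vertex $(i,j)$ to the next.

Each vertex depends on at most four of the independent events, and each event affects at most $3(2\Delta+5)$ vertices. Hence, once $4(e^{-h}+\gamma h)\le1$,
$$\mathbb P(\text{all of }\Sigma\text{ is closed})\le\big(4(e^{-h}+\gamma h)\big)^{|\Sigma|/(12(2\Delta+5))}.$$

Put $\alpha=e^{-(4M+6)n}$. Choose $\rho\le1/64$, depending only on $\delta$ and $M$, with $\rho^{\delta n}\le\alpha^3$. Choose $h$ large and then $\gamma_0\le1$ small, so that (2) holds for all $\gamma<\gamma_0$. These choices depend only on $\Delta,\delta,M$.

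Lemma 1(ii) with $T=\lceil\alpha^{-2}\rceil$ gives
$$\mathbb P_x(\tau\le h\alpha^{-2})\le36\alpha\qquad\text{for every covering }x.\tag{6}$$
In particular, $\mathbb E\tau\ge e^n$ for large $n$.

Now let $x$ be any nonzero state, and fix a covered edge $e$. For each edge $e'$, Lemma 1(i) with $T=8n$ gives an event of probability at least $1/2$ on which $e'$ is covered at time $8nh$. These $n-1$ events are increasing in the independent indicators of goodness. By the Harris–FKG inequality, the state at time $8nh$ is covering with probability at least $2^{-n}$. With $t_*=8nh+4$, Lemma 7 gives
$$\mathbb P_x(X(t_*)\in\cdot)\ge\alpha\,\pi(\cdot)\qquad\text{for every }x\ne0.\tag{7}$$

### Step 3: regeneration

We use the splitting construction [N] for the chain $Y_j=X(jt_*)$. At each step toss an independent coin with success probability $\alpha$. From a nonzero state, draw the next state from $\pi$ after a success, and from the residual kernel provided by (7) after a failure. The state $0$ stays absorbing.

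Let $S_1<S_2<\cdots$ be the steps with a success, and put $S_0=0$. Let $J=\min\{i:Y_{S_i}=0\}$. Then
$$t_*S_{J-1}\le\tau\le t_*S_J.\tag{8}$$
From any covering state, (6) and Markov's inequality give
$$\mathbb P(J=1)\le36\alpha+\mathbb P(t_*S_1>h\alpha^{-2})\le36\alpha+\alpha t_*/h\to0 .$$

Given $J>1$, the variable $J-1$ is geometric with parameter $q=\mathbb P_\pi(J=1)$. Since $\pi$ is supported on covering states, $q\to0$. Also $q\ge(1-e^{-\gamma})^ne^{-Mn}$, because from $\pi$ all neurons leak in unit time, with no spike, with at least this probability. Hence $qJ\Rightarrow\mathrm{Exp}(1)$.

The variables $\alpha(S_i-S_{i-1})$ are independent, with mean $1$ and variance at most $1$. By the Hájek–Rényi maximal inequality,
$$\mathbb P\Big(\sup_{i\ge i_0}|\alpha S_i/i-1|>\varepsilon\Big)\le\frac2{\varepsilon^2i_0},$$
uniformly in $n$. Since $J\to\infty$ in probability, (8) gives $\alpha q\tau/t_*\Rightarrow\mathrm{Exp}(1)$.

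Wald's identity gives $\mathbb E\tau\le t_*(1+1/q)/\alpha$. Together with Fatou's lemma, this shows that $\alpha q\,\mathbb E\tau/t_*\to1$. Hence $\tau/\mathbb E\tau\Rightarrow\mathrm{Exp}(1)$. The lower bound on $q$ also gives $\mathbb E\tau\le e^{Cn}$, with $C$ independent of $n$. ∎
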